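\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\bX}{\mathbb X}
\newcommand{\la}{\lambda}
\newcommand{\ot}{\otimes}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Gv}{{\check G}}
\newcommand{\Tv}{{\check T}}
\newcommand{\Uv}{{\check U}}
\newcommand{\alv}{{\check\alpha}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\OO}{\mathbf O}
\newcommand{\oo}{\mathcal O}
\newcommand{\X}{\mathscr X}
\newcommand{\B}{\mathscr B}
\newcommand{\dd}{\mathscr D}
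\newcommand{\wN}{\widetilde{\mathcal N}}
\newcommand{\wg}{\widetilde{\mathfrak g}}
\newcommand{\sS}{\mathrm S}
\newcommand{\M}{\mathbf M}
\newcommand{\D}{\mathbf D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\sW}{\mathsf W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\fS}{\mathfrak S}
\newcommand{\kalg}{\kappa^{\mathrm{alg}}}
\newcommand{\ktop}{\kappa^{\mathrm{top}}}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\title{Differential operators on $G/U$ and the affine Grassmannian over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the equivariant cohomology of the cofibers of the regular perverse sheaf on the affine Grassmannian, with integer coefficients, with the ring of asymptotic crystalline differential operators on the basic affine space of the dual group. No prime is inverted, and the isomorphism respects products, the Weyl group actions and change of coefficients. This extends a theorem of Ginzburg--Riche from $\C$ to every coefficient ring of the geometric Satake equivalence. For an arbitrary spherical perverse sheaf we obtain a spectral sequence. Along the way we prove that dominant line bundles on the cotangent bundle of the flag variety have no higher cohomology in any characteristic.
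\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\Gv$ be a complex reductive group with maximal torus $\Tv$, affine Grassmannian $\Gr$ and Langlands dual group $G$. Let $A=\Tv\times\C^\times$ act on $\Gr$, the second factor by loop rotation. The fixed points are indexed by the weights $\la$ of $G$, and we write $i_\la$ for their inclusions. Ginzburg and Riche \cite{GR} computed $H^\bullet_A(i_\la^!\cF)$ for every spherical perverse sheaf $\cF$ with complex coefficients. Since complex representations of $G$ are semisimple, their theorem is equivalent to its special case for the ind-perverse sheaf attached to the regular representation. In that case it says that the cofibers together form the algebra of asymptotic differential operators on $\X=G/U$.

The Satake equivalence holds over every commutative Noetherian ring $k$ of finite global dimension \cite{MV}. We call such a ring a \emph{coefficient ring}. The aim of this paper is to prove the theorem of Ginzburg--Riche in the same generality.

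\subsection{}
We take $\Gv$ semisimple of adjoint type, so that $G$ is simply connected. The general case follows by extension of scalars (\S\ref{ss:general}). Let $\cR_k$ be the ind-perverse sheaf attached to $k[G]$, and put $d_\la=\la(2\check\rho)$. Let $\dd_\hbar(\X_k)$ be the ring of asymptotic differential operators on $\X_k$, taken without divided powers. Our main result is the following (see Theorem \ref{thm:main}).

\begin{thm*}
For every coefficient ring $k$, in particular for $\Z$ and for every field, there is a canonical $G$-equivariant isomorphism of graded rings
\[
\bigoplus_\la H_A^{\bullet+d_\la}(i_\la^!\cR_k)\ \cong\ \dd_\hbar(\X_k).
\]
It identifies the action of the Weyl group coming from $\Gr$ with the Gelfand--Graev action. Each summand is a free module over $H_A^\bullet(\mathrm{pt},k)$, and both sides commute with change of coefficients.
\end{thm*}

One might expect bad primes to be excluded here. Indeed $\cR_\Z$ is filtered by costandard sheaves, and Juteau \cite{Ju} showed that the cofibers of these can have torsion at bad primes. The theorem shows that none of this torsion survives in $\cR_\Z$.

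\subsection{}
Let $\cF$ be the sheaf attached to an arbitrary $G_k$-module $V$. We construct a spectral sequence
\[
H^i\bigl(G_k,\,V\ot\dd_\hbar(\X_k)^j_\la\bigr)\ \Longrightarrow\ H_A^{i+j+d_\la}(i_\la^!\cF)
\]
(Theorem \ref{thm:ss}). Its edge morphism is the isomorphism of \cite{GR} when $k=\C$. Over a field of good characteristic, the edge morphism is bijective for all $\la$ if and only if $V$ has a good filtration (Theorem \ref{thm:good}). So the formula of \cite{GR} cannot hold verbatim for all $V$. We do not know whether the spectral sequence always degenerates.

\subsection{}
The proof takes the complex theorem as an input. What has to be added is that the cofibers of $\cR_{\Fp}$ satisfy parity vanishing. This rests on two results, each valid for all $p$.

The first is that dominant line bundles on $\wN=T^*(G/B)$ have no higher cohomology (Theorem \ref{thm:van}). This is due to Broer \cite{Br} in characteristic zero. In good characteristic it is due to Kumar--Lauritzen--Thomsen \cite{KLT}, after earlier work of Andersen--Jantzen \cite{AJ}. Their Frobenius splitting of $\wN$ uses a Springer isomorphism, which is not available at bad primes. We use instead the reduced trace of the Azumaya algebra of twisted differential operators \cite{BMR}. The Steinberg module enters much as it does in \cite{KLT} and in the Andersen--Haboush proof of Kempf's theorem.

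The second is a parity theorem for cofibers far from the walls of the dominant cone (Proposition \ref{prop:parity}). To prove it we extend the Satake functor to $B$-modules by means of Wakimoto sheaves, an idea which goes back to \cite{AB,ABG}. We then argue by induction on the degree, using one minimal parabolic subgroup at a time. This induction is a topological counterpart of the reflection argument in \cite[\S3.2]{KLT}.

\subsection{}
The closest earlier result with modular coefficients is due to Mautner--Riche \cite[\S1.6]{MR}. They treat tilting modules and dominant $\la$, without loop rotation, over a field of very good characteristic, and they obtain the existence of an isomorphism rather than a canonical one. Together with \cite{AR}, their work also proves that stalks of standard sheaves have no torsion at good primes (the Mirkovi\'c--Vilonen conjecture). Achar--Dhillon--Riche \cite{ADR} rely on this to compute semi-infinite stalks in good characteristic, and leave bad characteristic open. Corollary \ref{cor:stable} proves the stable case of the Mirkovi\'c--Vilonen conjecture at every prime.

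In another direction, Macerato \cite{Ma} and Macerato--Wei--Yu \cite{MWY} have replaced $\Tv$ by a Levi subgroup, keeping complex coefficients. We do not consider Levi subgroups in this sense.

\subsection{Description of the paper}
Section \ref{sec:statement} contains the precise statements. Sections \ref{sec:van} and \ref{sec:D} concern the group $G$: we prove the vanishing theorem and apply it to differential operators. Section \ref{sec:Satake} collects what we need about the Satake equivalence, and Section \ref{sec:Wak} extends it to $B$-modules. The main results are proved in Section \ref{sec:proofs}, and Section \ref{sec:compl} contains complements.

\subsection{Conventions}
We fix a Borel subgroup $\check B=\Tv\Uv$ of $\Gv$. The Satake equivalence provides split group schemes $T\subset B=TU\subset G$ over $\Z$. The roots of $U$ are positive, $W$ is the Weyl group, and $\bX^+\subset\bX=X^*(T)=X_*(\Tv)$ is the set of dominant weights. We write $\la\le\mu$ if $\mu-\la$ is a sum of positive roots. On $\B=G/B$, and on schemes over it, $\oo(\la)$ is the line bundle attached to the character $-\la$ of $B$. We denote by $\nabla(\mu)$ the dual Weyl module of highest weight $\mu$.

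Modules over group schemes are rational, and need not be finitely generated. In a tensor product with a $k$-module, an object defined over $\Z$ is understood to be extended to $k$. A graded module is \emph{even} if it vanishes in odd degrees.

\section{Statement of the main results}\label{sec:statement}

\subsection{Verma modules and differential operators}
Let $\g,\fb,\fu,\ft$ be the Lie algebras of $G,B,U,T$ over $\Z$. Let $U_\hbar(\g)$ be the $\Z[\hbar]$-algebra generated by $\g$ with relations $xy-yx=\hbar[x,y]$, and let $\sS_\hbar=\sS(\ft)[\hbar]$. Both $\g$ and $\hbar$ have degree $2$. The universal Verma module of \cite[\S2.1]{GR} has the integral form
\[
\M(\la)=\bigl(U_\hbar(\g)/\fu U_\hbar(\g)\bigr)\ot\Z_{-\la}.
\]
Here $B$ acts on the first factor by the adjoint action. We make $\M(\la)$ a free $\sS_\hbar$-module by letting $t\in\ft$ act as left multiplication by $t-\hbar(\la+\rho)(t)$.

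Throughout, $K$ is one of the groups $A$, $\Tv$, $1$. We put $\sS_K=H_K^\bullet(\mathrm{pt},\Z)$, which is $\sS_\hbar$, $\sS(\ft)$, $\Z$ respectively, and $\M_K(\la)=\sS_K\ot_{\sS_\hbar}\M(\la)$. Thus
\[
\M_\Tv(\la)=\sS(\g/\fu)\ot\Z_{-\la},\qquad \M_1(\la)=\sS(\g/\fb)\ot\Z_{-\la}.
\]
The weight space of weight $-\la$ in $\M_K(\la)$ is $\sS_K$. Projecting onto it gives, for every $B_k$-module $V$, a morphism
\[
\kalg:\ (V\ot\M_K(\la))^B\to V_\la\ot\sS_K.
\]
When $V$ is a $G_k$-module, $(V\ot\M(\la))^B$ is also the space of $B$-equivariant morphisms of $(\sS_\hbar,U_\hbar(\g))$-bimodules $\M(0)\to V\ot\M(\la)$, by evaluation at the generator. This is the integral version of the space of intertwining operators in \cite{GR}.

For a smooth scheme $Y$, let $\dd_{\hbar,Y}$ be the sheaf of algebras generated by $\hbar$, functions and vector fields. The commutation relations are $\xi f-f\xi=\hbar\,\xi(f)$ and $\xi\xi'-\xi'\xi=\hbar[\xi,\xi']$. We write $\dd_\hbar(Y)$ for its global sections. On $\X=G/U$ this is the homogeneous sheaf attached to the $U$-module $U_\hbar(\g)/\fu U_\hbar(\g)$. So, as in \cite[Lemma 3.1.3]{GR}, the weight spaces for the right action of $T$ are
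\[
\dd_\hbar(\X_k)_\la=\Ind_B^G(k\ot\M(\la))=(k[G]\ot\M(\la))^B.
\]
We give them the resulting $\sS_\hbar$-module structure. We put $\D_\la=\dd_\hbar(\X_\Z)_\la$ and $\D_{K,\la}=\sS_K\ot_{\sS_\hbar}\D_\la$. Finally, let $\wN=G\times_B(\g/\fb)^*$ and $\wg=G\times_B(\g/\fu)^*$.

\subsection{Equivariant cohomology of cofibers}\label{ss:cofibers}
Let $\OO=\C[\![z]\!]$, and let $\boldsymbol\la\in\Gr$ be the class of $z^\la$. For a finitely generated $G_k$-module $V$, let $\cP(V)$ be the corresponding $\Gv(\OO)\rtimes\C^\times$-equivariant perverse sheaf. We set
\[
\sH^j_{K,\la}(V)=H_K^{j+d_\la}\bigl(i_\la^!\cP(V)\bigr),
\]
and extend this to all $G_k$-modules by taking inductive limits. This is a cohomological $\delta$-functor of $V$. By perversity it vanishes for $j<0$.

Let $\fS_\nu$ and $\mathfrak T_\nu$ be the orbits of $\boldsymbol\nu$ under the loop groups of $\Uv$ and of the opposite unipotent group. For an equivariant complex $X$ on $\Gr$ we put
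\[
\sF_\nu X=R\Gamma_c(\fS_\nu,X)[d_\nu].
\]
By Braden's theorem \cite{Bra} this is naturally isomorphic to the cohomology of $X[d_\nu]$ with supports in $\mathfrak T_\nu$. By \cite{MV}, $\sF_\nu\cP(V)$ is $V_\nu$, placed in degree $0$. The adjunction morphism $i_{\la!}i_\la^!X\to X$ therefore induces
\[
\ktop:\ \sH^\bullet_{K,\la}(V)\to V_\la\ot\sS_K.
\]
The normalizer of $\Tv$ gives isomorphisms $\Xi_w:\sH^\bullet_{K,\la}(V)\simto\sH^\bullet_{K,w\la}(V)$ for $w\in W$. They are $w$-semilinear over $\sS_K$ and shift degrees by the even integer $d_\la-d_{w\la}$.

There are also convolution morphisms $\sH_{A,\la}(V)\ot\sH_{A,\mu}(V')\to\sH_{A,\la+\mu}(V\ot V')$. One takes the external product of two classes at the point $(\boldsymbol\la,\boldsymbol\mu)$ of the convolution variety and pushes it forward to $\Gr$, see \cite[\S8.1]{GR}. This makes sense for any $k$, and it turns $\bigoplus_\la\sH_{A,\la}(k[G])$ into a ring.

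We will use the following theorem.

\begin{thm}[{\cite[Theorems 2.2.4, 2.3.1, 2.5.5, Proposition 8.1.5]{GR}}]\label{thm:GR}
Let $k=\C$ and $K\in\{A,\Tv\}$. For every $G$-module $V$ and every $\la$, the morphisms $\ktop$ and $\kalg$ are injective and have the same image. For $K=A$, the resulting isomorphisms take convolution to the product of differential operators, and $\Xi_w$ to the Gelfand--Graev operators.
\end{thm}

\subsection{The main theorems}
The Gelfand--Graev operators $\mathbf F_w$ on $\dd_\hbar(\X_k)$ are constructed in \S\ref{ss:Fourier}. They depend on a choice of generators of the simple root spaces of $\g$ over $\Z$.

\begin{thm}\label{thm:main}
Let $k$ be a coefficient ring and $\la\in\bX$.
\begin{enumerate}
\item For $V=k[G]$ and $K=A$, the morphisms $\ktop$ and $\kalg$ are injective and have the same image. They thus define an isomorphism of graded $\sS_\hbar$-modules and $G_k$-modules
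\[
\sH^\bullet_{A,\la}(k[G])\ \cong\ \dd_\hbar(\X_k)_\la.
\]
Both sides equal $k\ot\D_\la$, and $\D_\la$ is even and free over $\sS_\hbar$.
\item The sum of these isomorphisms is a ring isomorphism. It takes $\Xi_w$ to $\mathbf F_w$, for the root vectors provided by the Satake equivalence.
\item We have $\sH^\bullet_{\Tv,\la}(k[G])\cong\Gamma(\wg_k,\oo(\la))$. If $\la$ is dominant, then $\sH^\bullet_{1,\la}(k[G])\cong\Gamma(\wN_k,\oo(\la))$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:ss}
For every coefficient ring $k$, every $G_k$-module $V$ and every $\la\in\bX$, there is a functorial first quadrant spectral sequence
\[
E_2^{i,j}=H^i\bigl(G_k,V\ot\D^j_{K,\la}\bigr)\ \Longrightarrow\ \sH^{i+j}_{K,\la}(V).
\]
For $K=A$ its edge morphism
\[
\zeta_{V,\la}:\ \sH^\bullet_{A,\la}(V)\to(V\ot\dd_\hbar(\X_k)_\la)^G=(V\ot\M(\la))^B
\]
satisfies $\kalg\circ\zeta_{V,\la}=\ktop$, and is compatible with convolution and with the Weyl group.
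\end{thm}

\begin{thm}\label{thm:good}
Let $k$ be a field and $V$ a finite-dimensional $G_k$-module. If $\zeta_{V,\la}$ is injective for all dominant $\la$, then $V$ has a good filtration. Conversely, if $V$ has a good filtration and the characteristic of $k$ is zero or good for $G$, then $\zeta_{V,\la}$ is bijective for all $\la\in\bX$.
\end{thm}

\begin{thm}\label{thm:van}
For every field $k$, every $\la\in\bX^+$ and every $i>0$, we have $H^i(\wN_k,\oo(\la))=0$.
\end{thm}

\section{Line bundles on the Springer resolution}\label{sec:van}

In this section we prove Theorem \ref{thm:van}. By flat base change and semicontinuity we may work over an algebraically closed field of characteristic $p>0$.

\subsection{Large multiples}
The next lemma is a variant of an argument in \cite[\S3]{KLT}. We give the proof because $\fu$ and $(\g/\fb)^*$ need not be isomorphic in our setting.

\begin{lem}\label{lem:large}
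If $\la$ is dominant and $n\gg0$, then $H^i(\wN,\oo(n\la))=0$ for all $i>0$.
\end{lem}

\begin{proof}
Suppose first that $\la=0$. The $B$-module $\sS(\g/\fb)$ has a Koszul resolution with terms $\sS(\g)\ot\bigwedge^j\fb$. So it suffices to show that $H^i(\B,\oo(-\sigma))=0$ whenever $\sigma$ is a sum of fewer than $i$ distinct positive roots.

The weights $\rho-\sigma$, with $\sigma$ running over the sums of sets of positive roots, form a $W$-stable multiset in which $\rho$ occurs once. Hence $\rho-\sigma=w(\eta+\rho)$ with $\eta+\rho$ dominant and $\eta\le0$. By the strong linkage principle \cite[II.6.13]{Ja}, the cohomology of $\oo(-\sigma)$ vanishes unless some dominant weight is $\le\eta$, that is, unless $\eta=0$. In that case $\sigma$ is the sum of exactly $\ell(w)$ roots, and the cohomology is concentrated in degree $\ell(w)$, see \cite[II.6.15--6.18]{Ja}. This settles the case $\la=0$.

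In general, let $P\supset B$ be the parabolic subgroup such that $\oo(\la)$ descends to an ample bundle on $G/P$, and let $\mathfrak p$ be its Lie algebra. The module $\sS(\g/\fb)$ has a filtration with associated graded $\sS(\g/\mathfrak p)\ot\sS(\mathfrak p/\fb)$. By the tensor identity and the first case, applied to the flag variety $P/B$, we get $R^i\Ind_B^P\sS(\g/\fb)=0$ for $i>0$. This means that the proper morphism $f:\wN\to\g^*\times G/P$ satisfies $R^if_*\oo=0$ for $i>0$. The lemma follows from Serre's vanishing theorem applied to $f_*\oo$.
\end{proof}

\subsection{The reduced trace}

\begin{lem}\label{lem:descent}
Let $\la\in\bX$ and $i\ge0$. If $H^i(\wN,\oo(p\la))=0$, then $H^i(\wN,\oo(\la))=0$.
\end{lem}

\begin{proof}
Let $F:\B\to\B^{(1)}$ be the Frobenius morphism. Let $\mathcal L=\oo((p-1)\rho)$, and let $\dd$ be the sheaf of crystalline differential operators on $\mathcal L$. We use two facts from \cite[\S\S2.2--2.3]{BMR}, which hold for any line bundle on a smooth variety. First, $F_*\dd$ is the direct image of an Azumaya algebra $\mathbb D$ on $T^*\B^{(1)}=\wN^{(1)}$. Second, the action on $\mathcal L$ identifies the restriction of $\mathbb D$ to the zero section with $\mathcal End(F_*\mathcal L)$.

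By \cite[II.3.18--3.19]{Ja} we have $F_*\mathcal L\cong\mathrm{St}\ot\oo$, where the Steinberg module $\mathrm{St}=\Gamma(\B,\mathcal L)$ is a simple $\g$-module. By Burnside's theorem some $u\in U(\g)$ acts on $\mathrm{St}$ with trace $1$. We view $u$ as a global section of $\mathbb D$. Its reduced trace $f=\mathrm{Trd}(u)$ is a function on $\wN^{(1)}$ which equals $1$ on the zero section.

Multiplication by $f$ is the composition of the $\oo$-linear maps $u:\oo\to\mathbb D$ and $\mathrm{Trd}:\mathbb D\to\oo$. Hence its action on $H^i(\wN^{(1)},\oo(\la))$ factors through
\[
H^i\bigl(\wN^{(1)},\mathbb D\ot\oo(\la)\bigr)=H^i\bigl(\B,\dd\ot\oo(p\la)\bigr).
\]
The order filtration of $\dd\ot\oo(p\la)$ has associated graded the direct image of $\oo_{\wN}(p\la)$. So this group vanishes by assumption, and $f$ acts by zero.

On the other hand, $H^i(\wN^{(1)},\oo(\la))$ is nonnegatively graded by the degree along the fibers, and $f$ is $1$ plus terms of positive degree. So $f$ acts injectively, and the group is zero.
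\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:van}]
By Lemma \ref{lem:large} the vanishing holds for $p^r\la$ when $r$ is large. Now apply Lemma \ref{lem:descent} $r$ times.
\end{proof}

\section{Differential operators over the integers}\label{sec:D}

\subsection{Injectivity and freeness}

\begin{lem}\label{lem:alg-inj}
Let $k$ be a field and $K\in\{A,\Tv\}$. Then $\kalg$ is injective for every $B_k$-module $V$.
\end{lem}

\begin{proof}
We may assume that $k$ is algebraically closed. A nonzero element of the kernel for $K=A$ can be divided by the largest possible power of $\hbar$ and then reduced modulo $\hbar$. So it is enough to treat $K=\Tv$.

In that case an element of the kernel is a $B$-equivariant polynomial map $(\g/\fu)^*\to V\ot k_{-\la}$ which vanishes on $\ft^*$. Since $G$ is simply connected, every coroot is primitive in $\ft$. So there is $\xi\in\ft_k^*$ with $\xi(\alv)\neq0$ for all roots $\alpha$. The action morphism $U\times\ft^*\to(\g/\fu)^*$ has bijective differential at $(1,\xi)$. It is therefore dominant, and our map is zero.
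\end{proof}

\begin{lem}\label{lem:free}
Let $\la$ be dominant. Then $\Gamma(\wN_\Z,\oo(\la))$ is free of finite rank in each degree, and commutes with base change. Moreover $R^i\Ind_B^G\M(\la)=0$ for $i>0$, the $\sS_\hbar$-module $\D_\la$ is free, and $\D_{1,\la}=\Gamma(\wN_\Z,\oo(\la))$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:van} and cohomology and base change on $\B_\Z$, the complex $R\Ind_B^G(\sS^n(\g/\fb)\ot\Z_{-\la})$ is a free module of finite rank placed in degree $0$. This proves the first claim. Now filter $\M(\la)$ by the powers of the ideal $(\ft,\hbar)$. The filtration is finite in each degree, and its associated graded is $\sS_\hbar\ot\M_1(\la)$. Hence the higher induction vanishes, and $\D_\la$ has a filtration with associated graded the free module $\sS_\hbar\ot\Gamma(\wN_\Z,\oo(\la))$. The remaining claims follow.
\end{proof}

\subsection{Partial Fourier transforms and base change}\label{ss:Fourier}
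Let $\alpha$ be a simple root. Let $Q=\mathrm{SL}_2\ltimes U_P$ be the derived subgroup of the corresponding minimal parabolic subgroup $P$, where $\mathrm{SL}_2$ is embedded using the chosen root vector. Then $\X$ is the complement of the zero section in the symplectic vector bundle $\pi:\mathcal V=G\times_Q\mathbb A^2\to G/Q$.

Over $\C$, the partial Fourier transform $\mathbf F_\alpha$ is an automorphism of the sheaf of algebras $\pi_*\dd_{\hbar,\mathcal V}$, see \cite[\S3.2, Appendix B]{GR}. In a local symplectic trivialization it fixes the operators on the base, and on the fiber it is given by
\[
x_1\mapsto\partial_2,\qquad x_2\mapsto-\partial_1,\qquad\partial_1\mapsto-x_2,\qquad\partial_2\mapsto x_1.
\]
Such trivializations exist Zariski locally over $\Z$, so $\mathbf F_\alpha$ is defined over $\Z$. It commutes with $G$ and twists the right action of $T$ by $s_\alpha$. These identities hold over $\C$, hence over $\Z$ by flatness.

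Let $E$ be a $\Z[\hbar]$-module. Locally, $E\ot_{\Z[\hbar]}\dd_{\hbar,\mathcal V}$ is a direct sum of copies of $E\ot_\Z\oo$, on which $x_1,x_2$ form a regular sequence. So this sheaf has the same sections over $\mathcal V$ and over $\X$. We obtain isomorphisms, functorial in $E$,
\begin{equation}\label{eq:Fourier}
\mathbf F_\alpha:\ \Ind_B^G\bigl(E\ot_{\Z[\hbar]}\M(\la)\bigr)\simto\Ind_B^G\bigl(E\ot_{\Z[\hbar]}\M(s_\alpha\la)\bigr).
\end{equation}

\begin{prop}\label{prop:bc}
For every $\la\in\bX$ and every $\Z[\hbar]$-module $E$, the natural morphism $E\ot_{\Z[\hbar]}\D_\la\to\Ind_B^G(E\ot_{\Z[\hbar]}\M(\la))$ is bijective.
\end{prop}

\begin{proof}
By \eqref{eq:Fourier} we may assume that $\la$ is dominant. By Lemma \ref{lem:free}, the \v Cech complex computing $R\Ind_B^G\M(\la)$ is then a finite resolution of the flat $\Z[\hbar]$-module $\D_\la$ by flat modules. It stays exact after tensoring with $E$.
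\end{proof}

In particular $\dd_\hbar(\X_k)_\la=k\ot\D_\la$, and $(V\ot\D_\la)^G=(V\ot\M(\la))^B$ for every $G_k$-module $V$. The $\mathbf F_\alpha$ generate an action $w\mapsto\mathbf F_w$ of $W$ over $\C$ \cite[Lemma 3.2.1]{GR}, hence over $\Z$, hence over every $k$.

\section{Preliminaries on the Satake equivalence}\label{sec:Satake}

\subsection{Coefficients and fusion}\label{ss:fusion}
The Satake equivalence commutes with change of coefficients \cite{MV,BR}. Precisely, if $V$ is a $G_\Z$-module which is free of finite rank and $E$ is a finitely generated $k$-module, then $\cP(E\ot_\Z V)\cong E\ot^L_\Z\cP(V)$. Passing to limits, we get a universal coefficient sequence for every $k$-module $E$ and every torsion-free $G_\Z$-module $V$:
\begin{equation}\label{eq:uct}
0\to E\ot_\Z\sH^j_{K,\la}(V)\to\sH^j_{K,\la}(E\ot_\Z V)\to\mathrm{Tor}_1^\Z\bigl(E,\sH^{j+1}_{K,\la}(V)\bigr)\to0.
\end{equation}

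Let now $k$ be a field, and let $X$ be a constructible complex on $\Gr$ such that each $\sF_\nu X$ is concentrated in degree $0$. We put $h(X)=\bigoplus_\nu H^0(\sF_\nu X)$, and regard it as a $T$-module. Filtering $\Gr$ by the closed subsets $\bigcup_{d_\nu\le d}\fS_\nu$ gives an isomorphism
\[
h(X)\cong H^\bullet(\Gr,X).
\]
It is functorial and commutes with translation by any $z^\mu$. For $X=\cP(V)$ it is the usual identification of both sides with $V$.

We write $\delta_\mu$ for the skyscraper sheaf at $\boldsymbol\mu$, and $\star$ for convolution.

\begin{lem}\label{lem:fusion}
Let $\cF=\cP(V)$. For every constructible complex $X$ on $\Gr$ there is an isomorphism
\[
H^\bullet(\Gr,X\star\cF)\cong H^\bullet(\Gr,X)\ot H^\bullet(\Gr,\cF),
\]
functorial in $X$. If $X$ is spherical and perverse, it is the tensor structure of the fiber functor. If $X=\delta_\mu$, so that $X\star\cF=z^\mu_*\cF$, it is induced by translation by $z^\mu$.
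\end{lem}

\begin{proof}
Consider the convolution Grassmannian over $\mathbb A^1$ which classifies a modification of the trivial bundle at $0$, followed by a modification at $x\in\mathbb A^1$. It is a locally trivial fibration over $\Gr\times\mathbb A^1$ with fiber $\Gr$. The twisted product of $X$ and $\cF$ on it is locally an external product, constant along $\mathbb A^1$, and its support is proper over $\mathbb A^1$. So its direct image to $\mathbb A^1$ has constant cohomology sheaves. Comparing the fiber at $0$ with a fiber at $x\ne0$ gives the isomorphism.

For spherical $X$ this is the construction of \cite[Lemma 6.1]{MV}. For $X=\delta_\mu$, the element $z^\mu$ trivializes the family. At $x\ne0$ this trivialization differs from the product one by the action of $z^\mu\in\Tv(\C[\![z-x]\!])$. That group is connected, so it acts trivially on cohomology.
\end{proof}

\subsection{Comparison of lattices}

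\begin{lem}\label{lem:top-inj}
Let $k$ be a field and $K\in\{A,\Tv\}$. Suppose that $\sH_{1,\la}(V)$ is even. Then $\sH_{K,\la}(V)$ is a free graded $k\ot\sS_K$-module whose quotient by the augmentation ideal is $\sH_{1,\la}(V)$, and $\ktop$ is injective.
\end{lem}

\begin{proof}
The spectral sequence $\sS_K\ot\sH_{1,\la}(V)\Rightarrow\sH_{K,\la}(V)$ degenerates by parity, which proves the first claim. It remains to see that the kernel of $\ktop$ is a torsion module. For this we may take $V$ finite-dimensional.

The intersection of $\mathfrak T_\la$ with the support of $\cP(V)$ is a closed subset of a finite-dimensional representation $E$ of $A$ with origin $\boldsymbol\la$. The weights of $E$ have the form $-\alv+n\hbar$. The kernel of $\ktop$ is a quotient of the equivariant cohomology of a complex on $E\smallsetminus\{0\}$, so it is killed by the Euler class of $E$. This class is nonzero in $k\ot\sS_K$, because coroots are primitive.
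\end{proof}

\begin{lem}\label{lem:sat}
Let $\Lambda$ be $\Z$ or $\Z_{(p)}$, let $V$ be a torsion-free $G_\Lambda$-module, and let $K\in\{A,\Tv\}$. Suppose that $\sH_{1,\la}(V/\ell V)$ is even for every prime $\ell$ which is not invertible in $\Lambda$. Then $\kalg$, and the restriction of $\ktop$ to the even part of $\sH_{K,\la}(V)$, are injective and have the same image. The quotient of $V_\la\ot\sS_K$ by this image is torsion-free over $\Lambda$.
\end{lem}

\begin{proof}
Let $N$ be the even part of $\sH_{K,\la}(V)$, and let $L=(V\ot\M_K(\la))^B$. By Lemma \ref{lem:top-inj}, $\sH_{K,\la}(V/\ell V)$ is even. The long exact sequence for multiplication by $\ell$ then shows that $N$ is torsion-free and that $N/\ell N$ embeds in $\sH_{K,\la}(V/\ell V)$. Similarly $L$ is torsion-free, and $L/\ell L$ embeds in $(V/\ell V\ot\M_K(\la))^B$.

By Lemmas \ref{lem:top-inj} and \ref{lem:alg-inj}, the maps from $N$ and $L$ to $V_\la\ot\sS_K$ are thus injective modulo each $\ell$. By Theorem \ref{thm:GR} they are injective over $\Q$, with the same image. So $N$ and $L$ embed as submodules with torsion-free quotients and with the same $\Q$-span. Two such submodules are equal.
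\end{proof}

\subsection{A spectral sequence}

\begin{lem}\label{lem:ss}
Let $H$ be a flat affine group scheme over $k$. Let $\cH^\bullet$ be a $k$-linear $\delta$-functor from $H$-modules to $k$-modules which vanishes in negative degrees, and put $\cA^j=\cH^j(k[H])$. Suppose that $E\ot\cA^j\to\cH^j(E\ot k[H])$ is bijective for every $k$-module $E$. Then $\cA^j$ is an $H$-module, and there is a functorial first quadrant spectral sequence
\[
E_2^{i,j}=H^i(H,N\ot\cA^j)\ \Longrightarrow\ \cH^{i+j}(N).
\]
Its edge morphism $\cH^j(N)\to(N\ot\cA^j)^H$ is induced by the coaction $N\to N\ot k[H]$.
\end{lem}

\begin{proof}
Applying $\cH^j$ to the comultiplication makes $\cA^j$ a comodule. Consider the standard resolution $N\to N\ot k[H]\to N\ot k[H]^{\ot2}\to\cdots$, in which $H$ acts on the last factor. Cut it into short exact sequences and apply $\cH^\bullet$. This gives a first quadrant exact couple with $E_1^{i,j}=N\ot k[H]^{\ot i}\ot\cA^j$. The differential $d_1$ is that of the cobar complex, which computes $H^i(H,N\ot\cA^j)$.
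\end{proof}

\section{Wakimoto sheaves and $B$-modules}\label{sec:Wak}

In this section $k$ is a field.

\subsection{The Wakimoto t-structure}
Let $I\subset\Gv(\OO)$ be the inverse image of $\check B$, and let $\cC$ be the $I$-equivariant constructible derived category of $\Gr$. The orbits $\Gr_\la=I\cdot\boldsymbol\la$ are affine spaces. We denote by $\Delta_\la$ the extension by zero of $k[\dim\Gr_\la]$ from $\Gr_\la$, which is perverse.

For $w$ in the extended affine Weyl group, let $\mathsf T_w$ be the functor of convolution with the standard perverse sheaf on $IwI/I$. It is an autoequivalence of $\cC$, and $\mathsf T_w\mathsf T_{w'}\cong\mathsf T_{ww'}$ when lengths add. (See \cite[\S3.2]{AB}; the proofs do not depend on the field of coefficients.) For dominant $\mu$ we put $J_\mu=\mathsf T_{z^\mu}$, so that $J_\mu J_{\mu'}\cong J_{\mu+\mu'}$.

A suitable product of root subgroups $U_\mu\subset\Uv(\OO)$, of dimension $d_\mu$, maps isomorphically onto both $Iz^\mu I/I$ and $\Gr_\mu$. Hence $J_\mu\Delta_0=\Delta_\mu$. Moreover, in the $\Tv$-equivariant category we have
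\[
J_\mu X=m_!(k\boxtimes X)[d_\mu],\qquad m:U_\mu\times\Gr\to\Gr,\quad m(u,x)=uz^\mu x.
\]
The Gysin morphism of the point $1\in U_\mu$ gives a natural $\Tv$-equivariant morphism
\[
\theta_\mu:\ z^\mu_*X[-d_\mu]\to J_\mu X.
\]
Since $m^{-1}(\fS_{\mu+\nu})=U_\mu\times\fS_\nu$, it induces isomorphisms
\begin{equation}\label{eq:FJ}
\sF_\nu X\simto\sF_{\mu+\nu}J_\mu X.
\end{equation}
Gysin morphisms compose, so these isomorphisms are compatible with $J_\mu J_{\mu'}\cong J_{\mu+\mu'}$.

The \emph{Wakimoto sheaf} attached to $\nu\in\bX$ is $\sW_\nu=J_\mu^{-1}\Delta_{\mu+\nu}$, where $\mu$ is any weight such that $\mu$ and $\mu+\nu$ are dominant. By \eqref{eq:FJ}, $\sF_\eta\sW_\nu$ is $k$ for $\eta=\nu$, and is zero otherwise.

\begin{prop}\label{prop:heart}
We have $\Hom^\bullet_\cC(\sW_\nu,\sW_{\nu'})=0$ unless $\nu\le\nu'$. The objects $X$ such that every $\sF_\nu X$ is concentrated in degree $0$ form the heart $\cW$ of a bounded t-structure on $\cC$. Objects of $\cW$ have finite length, the simple ones are the $\sW_\nu$, and $h$ is exact and faithful on $\cW$.
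\end{prop}

\begin{proof}
Up to isomorphism, $\Hom^\bullet(\sW_\nu,\sW_{\nu'})$ depends only on $\nu'-\nu$. So we may replace the pair by $\Delta_\la,\Delta_{\la'}$, with $\la,\la'$ dominant and $\la'-\la=\nu'-\nu$. The space vanishes unless $\Gr_\la\subset\overline{\Gr_{\la'}}$, which forces $\la\le\la'$. For $\la=\la'$ it is $k\ot\sS(\ft)$.

If $\nu<\nu'$, choose a simple root $\alpha$ with $(\nu'-\nu)(\alv)>0$, and put $s=s_\alpha$. We can arrange that $\la(\alv)=0$. Then $\Gr_\la$ is stable under the parahoric subgroup $I_s=I\cup IsI$, so $\mathsf T_s\Delta_\la\cong\Delta_\la[-1]$. Also $\mathsf T_s\Delta_{s\la'}\cong\Delta_{\la'}$. Therefore
\[
\Hom^i(\Delta_\la,\Delta_{\la'})\cong\Hom^{i-1}(\Delta_\la,\Delta_{s\la'}),
\]
and this vanishes for $i\le0$ by perversity.

Next we show that the $\sW_\nu$ generate $\cC$. The support $Z$ of an object $X$ meets only finitely many $\fS_\nu$. Each of these intersections lies in $z^{-n\rho}\Uv(\OO)z^{n\rho}\cdot\boldsymbol\nu$ for some $n$. So for $\mu$ sufficiently dominant, $z^\mu Z$ is contained in a union of orbits $\Gr_\eta$ with $\eta$ dominant. The stalks of $J_\mu X$ vanish outside this union. Hence $J_\mu X$ lies in the triangulated category generated by the corresponding $\Delta_\eta$, as required.

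Thus every object is an iterated extension of shifts of Wakimoto sheaves. Suppose that in such an extension a piece $\sW_\nu[a]$ immediately precedes a piece $\sW_{\nu'}[b]$ with $a<b$. The connecting morphism lies in $\Hom^{a-b+1}(\sW_{\nu'},\sW_\nu)$, so it is zero or invertible. The two pieces can therefore be exchanged or cancelled. It follows that the extension closures of $\{\sW_\nu[n]\}_{n\ge0}$ and of $\{\sW_\nu[n]\}_{n\le0}$ form a bounded t-structure. Its heart is the extension closure of the $\sW_\nu$, and these are its simple objects.

Finally, each $\sF_\nu$ is t-exact, and $h$ sends each simple object to a line. This gives the description of the heart and the properties of $h$.
\end{proof}

In particular $\cP(V)$ lies in $\cW$. By \eqref{eq:FJ}, $J_\mu$ is an exact autoequivalence of $\cW$, and $h(J_\mu X)=k_\mu\ot h(X)$.

\subsection{Realization of $B$-modules}
All modules in this subsection are finite-dimensional. We say that a linear map $h(X)\to h(Y)$ \emph{lifts} if it comes from a morphism $X\to Y$ in $\cW$. Such a morphism is unique, since $h$ is faithful.

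\begin{lem}\label{lem:lift}
Let $\mu$ be dominant, and let $V,V'$ be $G$-modules. Every morphism of $B$-modules $k_\mu\ot V\to V'$ lifts to a morphism $J_\mu\cP(V)\to\cP(V')$.
\end{lem}

\begin{proof}
Let $V(\mu)$ be the Weyl module, with highest weight vector $v_\mu$. By its universal property, the given morphism is the composition of $v_\mu\ot(-)$ with a morphism of $G$-modules $V(\mu)\ot V\to V'$. So it suffices to lift $v_\mu\ot(-)$.

The orbit $\Gr_\mu$ is open in the support of $\cP(V(\mu))$. Adjunction therefore gives a morphism $b:\Delta_\mu\to\cP(V(\mu))$ which sends the generator of $h(\Delta_\mu)$ to $v_\mu$. We have $J_\mu\cP(V)=\Delta_\mu\star\cP(V)$, and on this object $\theta_\mu$ is obtained by convolving the Gysin morphism $\delta_\mu[-d_\mu]\to\Delta_\mu$ with $\cP(V)$. By Lemma \ref{lem:fusion}, the morphism $b\star\mathrm{id}$ induces $v\mapsto v_\mu\ot v$.
\end{proof}

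We will use the following consequence of Serre's theorem on global generation. If $P\supset B$ is parabolic, $C$ is a $P$-module, and $\oo(\mu)$ is a sufficiently ample line bundle on $G/P$, then
\begin{equation}\label{eq:embed}
k_\mu\ot C\ \text{ embeds, as a $P$-module, in a $G$-module.}
\end{equation}

\begin{prop}\label{prop:Psi}
There is an exact $k$-linear functor $\Psi$ from finite-dimensional $B$-modules to $\cW$, together with a natural isomorphism of $T$-modules $h\Psi(N)\cong N$. There are natural isomorphisms
\[
\Psi(V)\cong\cP(V)\quad\text{for $G$-modules $V$},\qquad\Psi(k_\mu\ot N)\cong J_\mu\Psi(N)\quad\text{for }\mu\in\bX^+,
\]
compatible with $h$.
\end{prop}

\begin{proof}
Let $X\in\cW$ be equipped with an isomorphism of $T$-modules $h(X)\cong N$. We say that $X$ \emph{realizes} $N$ if, for some dominant $\mu$, some embedding of $B$-modules of $k_\mu\ot N$ into a $G$-module $V$ lifts to $J_\mu X\to\cP(V)$. By Lemma \ref{lem:lift} and \eqref{eq:embed}, we may then replace $\mu$ by $\mu+\mu'$ for any sufficiently dominant $\mu'$.

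\emph{Every $N$ has a realization.} By \eqref{eq:embed}, we can choose embeddings $k_\mu\ot N\subset V$ and $k_{\mu'}\ot(V/(k_\mu\ot N))\subset V'$. Let $Y$ be the kernel of the lift $J_{\mu'}\cP(V)\to\cP(V')$. Then $h(Y)=k_{\mu+\mu'}\ot N$. Composing the inclusion of $Y$ with the lift $J_{\mu'}\cP(V)\to\cP(V(\mu')\ot V)$, we see that $J_{\mu+\mu'}^{-1}Y$ realizes $N$.

\emph{Every morphism lifts.} Let $X,X'$ realize $N,N'$, and let $g:N\to N'$ be a morphism. We may use the same $\mu$ for both, with embeddings $a:k_\mu\ot N\to V$ and $a':k_\mu\ot N'\to V'$. Let $C$ be the pushout of $a$ and $a'g$. Since $a$ is injective, so is $V'\to C$. Embed $k_{\mu'}\ot C$ in a $G$-module $V''$. By Lemma \ref{lem:lift} we obtain morphisms
\[
J_{\mu+\mu'}X\longrightarrow\cP(V'')\longleftarrow J_{\mu+\mu'}X'.
\]
After applying $h$, the second is injective and the first is its composition with $g$. Since $h$ is exact and faithful, the first morphism factors through the second. Applying $J_{\mu+\mu'}^{-1}$ gives a lift of $g$.

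So realizations are unique up to unique isomorphism, and they define a functor $\Psi$. It is exact because $h\Psi$ is exact. Finally, $\cP(V)$ realizes $V$, and if $X$ realizes $N$ then $J_\mu X$ realizes $k_\mu\ot N$.
\end{proof}

\subsection{Cofibers}\label{ss:H}
For $K\in\{\Tv,1\}$ we put
\[
\cH^j_K(N)=H^j_K\bigl(i_0^!\Psi(N)\bigr),
\]
and we extend this $\delta$-functor to all $B$-modules by inductive limits. As in \S\ref{ss:cofibers}, there is a natural morphism $\ktop:\cH^\bullet_\Tv(N)\to N^T\ot\sS(\ft)$. We call $\la$ \emph{almost dominant} if $\la(\check\beta)\ge-1$ for all positive roots $\beta$.

\begin{lem}\label{lem:H}
\begin{enumerate}
\item If $\la$ is almost dominant, there is an isomorphism
\[
\cH^j_K(N\ot k_{-\la})\cong H_K^{j+d_\la}\bigl(i_\la^!\Psi(N)\bigr),
\]
natural in the finite-dimensional module $N$ and compatible with $\ktop$. In particular $\cH_K(V\ot k_{-\la})\cong\sH_{K,\la}(V)$ for every $G$-module $V$.
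\item We have $\cH^j_K=0$ for $j<0$, and $\cH^j_1(k)=0$ for $j\neq0$. If $N$ has no weight $\ge0$, then $\cH^\bullet_K(N)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Note first that a bounded $\Tv$-equivariant complex on a point has the same lowest nonzero degree as its equivariant cohomology. In particular, equivariant cohomology detects isomorphisms between such complexes.

Let $\la$ be almost dominant. The affine root subgroups of $I$ which move $\boldsymbol\la$ are then all attached to positive roots, so $\Gr_\la\subset\fS_\la$. Consider the extension by zero of the shifted dualizing complex $\omega_{\Gr_\la}[-d_\la]$. By Proposition \ref{prop:heart} it lies in $\cW$ and is isomorphic to $\sW_\la$. Hence composition with the Gysin morphism $\epsilon_\la:\delta_\la[-d_\la]\to\sW_\la$ gives, for $X\in\cC$, an isomorphism
\begin{equation}\label{eq:HomW}
\Hom_\cC^j(\sW_\la,X)\simto H_\Tv^{j+d_\la}(i_\la^!X).
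\end{equation}

Let $\mu$ be dominant. Taking $j=0$ and $X=\sW_{\la+\mu}$ in \eqref{eq:HomW} for the weight $\la+\mu$, we see that $\epsilon_{\la+\mu}$ spans the space of $\Tv$-equivariant morphisms with the same source and target. The morphism $\theta_\mu\circ z^\mu_*\epsilon_\la[-d_\mu]$ lies in this space, and it is nonzero by \eqref{eq:FJ}. So it is a nonzero multiple of $\epsilon_{\la+\mu}$.

Now $\theta_\mu$ induces a morphism
\begin{equation}\label{eq:transl}
i_\la^!X[d_\la]\to i_{\la+\mu}^!J_\mu X[d_{\la+\mu}].
\end{equation}
By naturality of $\theta_\mu$, its effect on equivariant cohomology corresponds under \eqref{eq:HomW} to a nonzero multiple of the bijection given by the equivalence $J_\mu$. So \eqref{eq:transl} is an isomorphism. By construction it is compatible with \eqref{eq:FJ}.

To prove (1), choose $\mu$ such that $\la+\mu$ is dominant, and apply \eqref{eq:transl} twice:
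\[
i_0^!\Psi(N\ot k_{-\la})\ \simto\ i_{\la+\mu}^!\Psi(N\ot k_\mu)[d_{\la+\mu}]\ \xleftarrow{\sim}\ i_\la^!\Psi(N)[d_\la].
\]
For (2), we have $\cH^j_\Tv(N)=\Hom^j(\sW_0,\Psi(N))$ by \eqref{eq:HomW}. We also have $\Psi(k_\nu)\cong\sW_\nu$ and $\sW_0=\delta_0$. The claims now follow from Proposition \ref{prop:heart} and the remark at the beginning of the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Parity}
We keep the notation of \S\ref{ss:H}, and write $\cH=\cH_1$. By Lemma \ref{lem:ss} we have $B$-modules $\cA^j=\cH^j(k[B])$ and a spectral sequence
\begin{equation}\label{eq:ssB}
H^i(B,N\ot\cA^j)\ \Longrightarrow\ \cH^{i+j}(N).
\end{equation}
In particular $\cH^j(N)=(N\ot\cA^j)^B$ when $N$ is injective.

Every injective $B$-module is a direct sum of modules $I_\nu=\Ind_T^Bk_\nu$. The weights of $I_\nu$ are $\le\nu$, the weight $\nu$ occurs only in the socle, and $\cH^j(I_\nu)=(\cA^j)_{-\nu}$. Hence Lemma \ref{lem:H}(2) gives:
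\begin{equation}\label{eq:weights}
\text{if $j\neq0$, every weight of $\cA^j$ has the form $-\nu$ with $\nu>0$.}
\end{equation}

\begin{lem}\label{lem:refl}
Let $\alpha$ be a simple root, with reflection $s$, fundamental weight $\varpi$ and minimal parabolic subgroup $P$. If $\cH^j(k[P]\ot k_{-\varpi})=0$, then $\cH^{j+2}(k[P]\ot k_{-s\varpi})=0$.
\end{lem}

\begin{proof}
By \eqref{eq:embed}, every finite-dimensional submodule $C\subset k[P]$ embeds in a $P$-module $V\ot k_{-\mu}$. Here $V$ is a finite-dimensional $G$-module and $\mu$ is any large multiple of $\rho-\varpi$. Since $k[P]$ is injective, the inclusion of $C$ extends to $V\ot k_{-\mu}\to k[P]$. Repeating this, we can write $k[P]$ as the inductive limit of a sequence $N_n=V_n\ot k_{-\mu_n}$, where the $\mu_n$ are increasing multiples of $\rho-\varpi$.

The spaces $\cH^j(N_n\ot k_{-\varpi})$ are finite-dimensional. So it suffices to show the following: if a transition map $N_n\to N_{n'}$ induces zero on $\cH^j(-\ot k_{-\varpi})$, then it induces zero on $\cH^{j+2}(-\ot k_{-s\varpi})$.

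Tensoring the transition map with $k_{\mu_{n'}}$ and applying $\Psi$, we get a morphism
\[
\phi:\ \Delta_{\mu_{n'}-\mu_n}\star\cP(V_n)\to\cP(V_{n'}).
\]
Both complexes are equivariant under the parahoric subgroup $I_s$, because $(\mu_{n'}-\mu_n)(\alv)=0$. Put $\la=\varpi+\mu_{n'}$. Then $\la$ is dominant, $s\la=s\varpi+\mu_{n'}$ is almost dominant, and $d_{s\la}=d_\la-2$. By Lemma \ref{lem:H}(1), the two maps in question are
\[
H^{j+d_\la}(i_\la^!\phi)\qquad\text{and}\qquad H^{j+d_\la}(i_{s\la}^!\phi).
\]
The points attached to $\la$ and $s\la$ lie on the same $I_s$-orbit, which is smooth and connected. The cohomology sheaves of the $!$-restrictions of our two complexes to this orbit are local systems. So the two maps are stalks of a single morphism of local systems, and they vanish simultaneously.
\end{proof}

\begin{prop}\label{prop:parity}
For every field $k$ and every odd $j$, we have $\cA^j=0$.
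\end{prop}

\begin{proof}
For $\alpha$ and $P$ as in Lemma \ref{lem:refl}, let $\mathscr A^j$ be the quasi-coherent sheaf on $P/B\cong\mathbb P^1$ attached to $\cA^j$. Put
\[
a^j_\alpha=\cH^j(k[P]\ot k_{-s\varpi}),\qquad b^j_\alpha=\cH^j(k[P]\ot k_{-\varpi}).
\]
Recall that $H^i(B,k[P]\ot-)=R^i\Ind_B^P$. So \eqref{eq:ssB} reduces to exact sequences
\begin{gather*}
0\to H^1(\mathbb P^1,\mathscr A^{j-1}(-1))\to a^j_\alpha\to H^0(\mathbb P^1,\mathscr A^j(-1))\to0,\\
0\to H^1(\mathbb P^1,\mathscr A^{j-1}(1))\to b^j_\alpha\to H^0(\mathbb P^1,\mathscr A^j(1))\to0.
\end{gather*}
We prove by induction on the odd integer $j$ that $\cA^j=0$ and that $b^j_\alpha=0$ for all $\alpha$. This is clear for $j<0$. Assume it for $j-2$, where $j\geq1$. By Lemma \ref{lem:refl}, $a^j_\alpha=0$ for all $\alpha$.

Suppose that $\cA^j\neq0$. Then it contains a $B$-stable line $k_{-\nu}$, and $\nu>0$ by \eqref{eq:weights}. There is therefore a simple root $\alpha$ with $\nu(\alv)\ge1$. For this root, $\mathscr A^j(-1)$ contains the line bundle $\oo(\nu(\alv)-1)$, which has a nonzero section. This contradicts $a_\alpha^j=0$. Hence $\cA^j=0$.

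The vanishing of $a^j_\alpha$ also gives $H^1(\mathbb P^1,\mathscr A^{j-1}(-1))=0$. Since $\mathscr A^{j-1}(1)$ is a quotient of $\mathscr A^{j-1}(-1)^{\oplus3}$, its first cohomology vanishes too. The second exact sequence now shows that $b^j_\alpha=0$.
\end{proof}

\subsection{The even part}
Fix $\nu\in\bX$. Over any field, $\nabla(\mu+\nu)$ has a simple $B$-socle. So for $\mu$ and $\mu+\nu$ dominant there is an embedding
\[
N_{\mu,\nu}:=\nabla(\mu+\nu)\ot k_{-\mu}\hookrightarrow I_\nu.
\]
Only finitely many weights of $I_\nu$ are $\ge0$, and their multiplicities are given by Kostant's partition function. By Kostant's multiplicity formula they have the same multiplicities in $N_{\mu,\nu}$, once $\mu$ is sufficiently dominant. The bound on $\mu$ does not depend on the field. For such $\mu$ the cokernel has no weight $\ge0$. By Lemma \ref{lem:H}, and because the weights of $\sS(\g/\fu)$ are $\le0$, we obtain
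\begin{equation}\label{eq:stab}
\sH_{K,\mu}(\nabla(\mu+\nu))\cong\cH_K(I_\nu),\qquad
\bigl(N_{\mu,\nu}\ot\sS(\g/\fu)\bigr)^B=\bigl(I_\nu\ot\sS(\g/\fu)\bigr)^B\cong k\ot\sS(\g/\fu)_{-\nu}
\end{equation}
for $K\in\{\Tv,1\}$. These identifications are compatible with $\ktop$ and $\kalg$.

\begin{prop}\label{prop:even}
For $k=\Fp$ there are isomorphisms of $B$-modules $\cA^{2n}\cong k\ot\sS^n(\g/\fb)$.
\end{prop}

\begin{proof}
Fix $\nu$, take $\mu$ as above, and let $V$ be the dual Weyl module of highest weight $\mu+\nu$ over $\Z_{(p)}$. By \eqref{eq:stab} and Proposition \ref{prop:parity}, $\sH_{1,\mu}(V/pV)$ is even. So is $\sH_{\Tv,\mu}(V/pV)$, by Lemma \ref{lem:top-inj}. The odd part of $\sH_{\Tv,\mu}(V)$ is therefore $p$-divisible. It is finitely generated in each degree, so it vanishes. Thus $\sH_{\Tv,\mu}(V/pV)$ is the reduction of $\sH_{\Tv,\mu}(V)$ modulo $p$.

Likewise $(V/pV\ot\M_\Tv(\mu))^B$ is the reduction of $(V\ot\M_\Tv(\mu))^B$. Indeed it contains this reduction, and by \eqref{eq:stab} over $\Q$ and over $\Fp$ the two have the same graded dimension. Lemma \ref{lem:sat} now shows that $\ktop$ and $\kalg$ have the same image for $V/pV$. They are injective by Lemmas \ref{lem:top-inj} and \ref{lem:alg-inj}.

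By \eqref{eq:stab}, it follows that the morphisms
\[
\cH_\Tv(N)\xrightarrow{\ \ktop\ }N^T\ot\sS(\ft)\xleftarrow{\ \kalg\ }(N\ot\sS(\g/\fu))^B
\]
are injective with the same image when $N=I_\nu$. The same then holds for every injective $B$-module $N$. Both morphisms are natural in $N$, so we get an isomorphism of functors on injective modules.

We now divide by $\ft$. On the left this gives $\cH(N)$, by Lemma \ref{lem:top-inj}. On the right it gives $(N\ot\sS(\g/\fb))^B$, because $(N\ot-)^B$ is exact. Evaluating at $k[B]$, and using naturality with respect to the comultiplication, we obtain the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof-main}
Let first $\la$ be dominant and $k=\Fp$. We apply \eqref{eq:ssB} to $k[G]\ot k_{-\la}$. By Lemma \ref{lem:H}(1), the abutment is $\sH_{1,\la}(k[G])$. By Propositions \ref{prop:parity} and \ref{prop:even}, the odd rows vanish and
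\[
E_2^{i,2n}=R^i\Ind_B^G\bigl(\sS^n(\g/\fb)\ot k_{-\la}\bigr).
\]
This is zero for $i>0$ by Theorem \ref{thm:van}. Hence
\begin{equation}\label{eq:modp}
\sH_{1,\la}(\Fp[G])\cong\Gamma(\wN_{\Fp},\oo(\la)).
\end{equation}
Using the $\Xi_w$, we conclude that $\sH_{1,\la}(\Fp[G])$ is even for all $\la\in\bX$ and all $p$.

By Lemma \ref{lem:sat}, $\ktop$ and $\kalg$ therefore identify the even part of $\sH_{A,\la}(\Z[G])$ with $\D_\la$, for every $\la$. Their common image has torsion-free cokernel.

We claim that the odd part vanishes. Using the $\Xi_w$ we may assume that $\la$ is dominant. For even $j$, the sequence \eqref{eq:uct} reads
\[
0\to\Fp\ot\D_\la^j\to\sH^j_{A,\la}(\Fp[G])\to\mathrm{Tor}_1^\Z\bigl(\Fp,\sH^{j+1}_{A,\la}(\Z[G])\bigr)\to0.
\]
By Lemma \ref{lem:free}, Lemma \ref{lem:top-inj} and \eqref{eq:modp}, the first two terms have the same finite dimension, namely that of the degree $j$ part of $\sS_\hbar\ot\Gamma(\wN_{\Fp},\oo(\la))$. So the odd part is torsion-free. It vanishes over $\C$ by Theorem \ref{thm:GR}, which proves the claim.

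We have shown that $\sH_{A,\la}(\Z[G])\cong\D_\la$. This module is free over $\sS_\hbar$, by Lemma \ref{lem:free} for dominant $\la$ and by means of the $\Xi_w$ in general. The Gysin sequences for a chain of subtori of $A$ then give $\sH_{K,\la}(\Z[G])\cong\D_{K,\la}$. So \eqref{eq:uct} yields
\begin{equation}\label{eq:allE}
\sH_{K,\la}(E\ot k[G])\cong E\ot\D_{K,\la}\qquad\text{for every $k$-module }E.
\end{equation}
For $K=A$, the maps $\ktop$ and $\kalg$ stay injective after tensoring with $k$, since their cokernel is torsion-free. The isomorphism is $G$-equivariant because both maps are natural in $V$. Together with Proposition \ref{prop:bc} for $E=k[\hbar]$, this proves (1). Part (3) follows from \eqref{eq:allE}, from Proposition \ref{prop:bc} for $E=k$, and from Lemma \ref{lem:free}.

It remains to prove (2). All the structures involved commute with change of coefficients, so we may take $k=\Z$. The groups are then torsion-free, and the required identities can be tested over $\C$. There they hold by Theorem \ref{thm:GR}.

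For the Weyl group we must also check that the complex root vectors used in \cite{GR} generate the root spaces over $\Z$. Write such a vector as $c\,e_\alpha$, where $e_\alpha$ is a generator. The Fourier transforms defined by $c\,e_\alpha$ and by $e_\alpha$ differ by the factor $c^{\pm1}$ on the weight space of the fundamental weight $\varpi$ attached to $\alpha$. Both map the lattice $\D_\varpi$ onto $\D_{s_\alpha\varpi}$: the first because it agrees with $\Xi_{s_\alpha}$, and the second by \eqref{eq:Fourier}. Hence $c=\pm1$. \qed

\subsection{Proof of Theorem \ref{thm:ss}}
By \eqref{eq:allE}, Lemma \ref{lem:ss} applies to the $\delta$-functor $\sH_{K,\la}$ on $G_k$-modules. This gives the spectral sequence. The target of the edge morphism is $(V\ot\M(\la))^B$ by Proposition \ref{prop:bc}.

The edge morphism is induced by the coaction $V\to V\ot k[G]$. The morphisms $\ktop$, $\kalg$, $\Xi_w$ and convolution are natural in the modules, and the coaction on a tensor product is the product of the coactions. So the stated compatibilities reduce to those of Theorem \ref{thm:main}. \qed

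\subsection{Proof of Theorem \ref{thm:good}}
Let $\la$ be dominant. In the spectral sequence for $K=A$, the term
\[
E_2^{1,0}=H^1\bigl(G,V\ot\Gamma(\B,\oo(\la))\bigr)
\]
embeds in $\sH^1_{A,\la}(V)$. The target of $\zeta_{V,\la}$ is even, so this term vanishes if $\zeta_{V,\la}$ is injective. Its vanishing for all dominant $\la$ is Donkin's criterion for the existence of a good filtration \cite[II.4.16]{Ja}.

Conversely, in good characteristic each graded piece of $\Gamma(\wN_k,\oo(\la))$ has a good filtration \cite[Theorem 7]{KLT}. By the proof of Lemma \ref{lem:free}, so does each $k\ot\D_\la^j$ with $\la$ dominant. Using the $\Xi_w$, the same holds for every $\la$. If $V$ also has a good filtration, then $E_2^{i,j}=0$ for $i>0$ by \cite[II.4.13]{Ja}, and the edge morphism is bijective. \qed

\section{Complementary results}\label{sec:compl}

\subsection{Cofibers of costandard sheaves}
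The sheaf $\cP(\nabla(\mu))$ is the costandard perverse sheaf attached to $\mu$. Its cofibers are dual to the stalks of the standard sheaf. The first corollary shows that, for a fixed difference of weights, Juteau's torsion disappears far from the walls.

\begin{cor}\label{cor:stable}
Fix $\nu\ge0$. For $\mu$ sufficiently dominant, the group $H^{j+d_\mu}(i_\mu^!\cP(\nabla(\mu+\nu)))$, with coefficients in $\Z$, is zero for odd $j$. For $j=2n$ it is free, and its rank is the number of ways of writing $\nu$ as an unordered sum of $n$ positive roots.
\end{cor}

\begin{proof}
By \eqref{eq:stab} and Propositions \ref{prop:parity} and \ref{prop:even}, the statement holds over $\Fp$ for every $p$, with a bound on $\mu$ that does not depend on $p$. The integral groups are finitely generated, so we conclude by \eqref{eq:uct}.
\end{proof}

The second corollary describes where the torsion does occur, in terms of $G$ alone.

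\begin{cor}
Let $k$ be any field, and let $\la$ be dominant. Then $\sH_{1,\la}(\nabla(\mu))$ is even for all dominant $\mu$ if and only if every graded piece of $\Gamma(\wN_k,\oo(\la))$ has a good filtration.
\end{cor}

\begin{proof}
If good filtrations exist, the spectral sequence of Theorem \ref{thm:ss} for $K=1$ and $V=\nabla(\mu)$ is concentrated in the column $i=0$. So its abutment is even.

For the converse, recall that $k[G]$ has a $G\times G$-stable filtration with subquotients $\nabla(-w_0\mu)\ot\nabla(\mu)$, see \cite[II.4.20]{Ja}. If all the $\sH_{1,\la}(\nabla(\mu))$ are even, the associated long exact sequences break into short ones. Then $\sH^j_{1,\la}(k[G])$ has a filtration with subquotients $\nabla(-w_0\mu)\ot\sH^j_{1,\la}(\nabla(\mu))$. We conclude by Theorem \ref{thm:main}(3).
\end{proof}

In view of \cite{Ju}, the good filtration theorem of \cite{KLT} therefore fails at bad primes in general, although its vanishing theorem remains true. In these cases the terms $E_2^{i,j}$ with $i>0$ are needed even for dual Weyl modules.

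\subsection{Arbitrary reductive groups}\label{ss:general}
Let $\Gv$ be any connected reductive group, with adjoint quotient $\Gv'$. We use primes for the objects attached to $\Gv'$. Thus $G'$ is the simply connected cover of the derived group of $G$. Let $\la'$ be the restriction of $\la$ to $T'$.

The component of $\Gr$ containing $\boldsymbol\la$ maps homeomorphically onto a component of $\Gr'$, equivariantly for $A\to A'$. Under the Satake equivalences this corresponds to restriction from $G$ to $G'$. The summand of $k[G]$ on which the center acts through $\la$ restricts isomorphically onto the analogous summand of $k[G']$. Since the cofibers of the latter are even, Theorem \ref{thm:main} gives
\[
H_A^{\bullet+d_\la}(i_\la^!\cR_k)\ \cong\ \sS_\hbar\ot_{\sS'_\hbar}\dd_\hbar(\X'_k)_{\la'}.
\]
The spectral sequence of Theorem \ref{thm:ss} then holds for $G$, with the same proof, once $\D_\la$ is replaced by $\sS_\hbar\ot_{\sS'_\hbar}\D'_{\la'}$.

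\end{document}
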